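\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[top=35mm,bottom=35mm,left=30mm,right=30mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ext}[1]{\left\|\wedge #1\right\|}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \emph{#2}\smallskip}

\begin{document}

\title[The optimal bound for $r$-neutralized PS entropy]{The Optimal Upper Bound for $r$-Neutralized Pfister--Sullivan Entropy in Finite Smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
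We determine how large the $r$-neutralized Pfister--Sullivan entropy of a $C^k$ system on a closed $m$-manifold can be, for every real $k>1$. Let $\X^+(f,\mu)$ be the integrated sum of the positive Lyapunov exponents.
\begin{enumerate}
\item[(i)] For every invariant measure $\mu$ and every $r>0$, this entropy is at most
\[
mr+\Bigl(1-\frac1k\Bigr)h_\mu(f)+\frac1k\X^+(f,\mu).
\]
This improves the upper bounds of Chen, Xie and Zhou.
\item[(ii)] The bound is attained by diffeomorphisms for all $k>1$, $m\geq2$ and $r>0$.
\item[(iii)] The same method gives every $C^k$ map a symbolic extension with entropy function $h_\mu(f)+\X^+(f,\mu)/(k-1)$. This proves the quantitative conjecture of Downarowicz and Newhouse for all $k$ and $m$. The range $k\leq2$ is due to Luo and Yang.
\end{enumerate}
\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec 1}

The entropy of a smooth system is created at two kinds of scales. Part of it is visible at a fixed resolution. The rest comes from oscillations of the map on arbitrarily small sets, and is limited by the smoothness. Ruelle's inequality \cite{Rue78} bounds the entropy of a $C^1$ map by the sum of the positive Lyapunov exponents. At the other extreme, Yomdin's theory \cite{Yom87,Gro87} shows that small scales contribute nothing for $C^\infty$ maps \cite{New89,Buz97}. For finite smoothness they can contribute \cite{Mis73,DN05,Buz14}, and the problem is to decide how much.

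Neutralized entropies examine small scales directly, by letting the resolution decay exponentially with time. They were introduced by Ben Ovadia and Rodriguez-Hertz \cite{OH24}, and Dong and Qiao \cite{DQ25} studied them at a fixed rate of decay $r>0$. Chen, Xie and Zhou \cite{CXZ26} combined this idea with the empirical measures of Pfister and Sullivan \cite{PS07}, as follows.

Throughout, $M$ is a closed Riemannian $m$-manifold. For a continuous map $f:M\to M$, let $\mathcal M_f(M)$ be the set of invariant probability measures and put $d_n(x,y)=\max_{0\leq t<n}d(f^tx,f^ty)$. Let $s_n(Z,\epsilon)$ be the largest cardinality of a subset of $Z$ whose points are at mutual $d_n$-distance at least $\epsilon$, with $s_n(\emptyset,\epsilon)=1$. For a set $F$ of probability measures, let
\[
M_{n,F}=\Bigl\{x\in M:\frac1n\sum_{t=0}^{n-1}\delta_{f^tx}\in F\Bigr\}.
\]
The \emph{upper $r$-neutralized Pfister--Sullivan (PS) entropy} of $\mu\in\mathcal M_f(M)$ is
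\[
\overline h_\mu^{PS,r}(f,M)=\inf_{F\ni\mu}\limsup_{n\to\infty}\frac1n\log s_n(M_{n,F},e^{-nr}),
\]
where $F$ runs over the weak$^*$ neighborhoods of $\mu$. The lower entropy $\underline h_\mu^{PS,r}(f,M)$ is defined with $\liminf$. For a homeomorphism, the maximum of $\overline h_\mu^{PS,r}(f,M)$ over $\mu$ is the exponential growth rate $\overline h^r_{top}(f,M)$ of $s_n(M,e^{-nr})$ \cite[Theorem 1.2]{CXZ26}.

Denote by $\X^+(f,\mu)$ the integral of the sum of the positive Lyapunov exponents, with multiplicity, and by $\X^+_{\max}(f,\mu)$ the integral of the positive part of the largest one. For a diffeomorphism, set
\[
\Phi_1^*(f,\mu)=\min_\pm\X^+(f^{\pm1},\mu),\qquad
\Phi_2^*(f,\mu)=\min_\pm\X^+_{\max}(f^{\pm1},\mu).
\]
For a $C^k$ diffeomorphism with an integer $k\geq2$, it is proved in \cite[Theorem 1.3]{CXZ26} that
\begin{equation}\label{equ 1.1}
\overline h_\mu^{PS,r}(f,M)\leq mr+\min\Bigl\{\Phi_1^*(f,\mu),\ h_\mu(f)+\frac mk\Phi_2^*(f,\mu)\Bigr\}.
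\end{equation}
The first of these bounds holds for $k=1$ as well. The second comes from Yomdin's theory, which Dong and Qiao \cite{DQ26} also apply to $\overline h^r_{top}$. Neither bound implies the other. Our main result replaces both by a single estimate. Here $k$ may be any real number greater than $1$, with the usual H\"older meaning.

\begin{theorem}[Upper bound]\label{thm 1.1}
Let $k>1$ and let $f:M\to M$ be a $C^k$ map. For every $r>0$ and $\mu\in\mathcal M_f(M)$,
\[
\overline h_\mu^{PS,r}(f,M)\leq mr+h_\mu(f)+\frac{\X^+(f,\mu)-h_\mu(f)}{k}.
\]
If $f$ is a diffeomorphism, then
\begin{equation}\label{equ 1.2}
\overline h_\mu^{PS,r}(f,M)\leq mr+h_\mu(f)+\frac{\Phi_1^*(f,\mu)-h_\mu(f)}{k}.
\end{equation}
\end{theorem}

Since $h_\mu(f)\leq\Phi_1^*\leq m\Phi_2^*$, the estimate \eqref{equ 1.2} implies \eqref{equ 1.1}. For ergodic $\mu$ it is strictly stronger unless $h_\mu(f)=\Phi_1^*(f,\mu)$. It is linear in $1/k$, and its two ends are the $C^1$ bound and the $C^\infty$ formula $h_\mu(f)+mr$ of \cite{CXZ26}. Taking the maximum over $\mu$ gives
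\[
\overline h_{top}^r(f,M)\leq mr+\Bigl(1-\frac1k\Bigr)h_{top}(f)+\frac1k\sup_{\mu\in\mathcal M_f(M)}\Phi_1^*(f,\mu).
\]
The next theorem shows that none of the coefficients in \eqref{equ 1.2} can be lowered.

\begin{theorem}[Sharpness]\label{thm 1.2}
Let $k>1$ and $m\geq2$. There are a $C^k$ diffeomorphism $f$ of a closed $m$-manifold $M$ and an ergodic measure $\mu$ with $h_\mu(f)<\Phi_1^*(f,\mu)$ such that, for every $r>0$,
\[
\underline h_\mu^{PS,r}(f,M)=\overline h_\mu^{PS,r}(f,M)=mr+h_\mu(f)+\frac{\Phi_1^*(f,\mu)-h_\mu(f)}{k}.
\]
If $m\geq4$, the ratio $h_\mu(f)/\Phi_1^*(f,\mu)$ can be any prescribed number in $[0,1)$.
\end{theorem}

In the opposite direction, $\underline h_\mu^{PS,r}(f,M)\geq h_\mu(f)+mr$ for ergodic measures of $C^{1+\alpha}$ diffeomorphisms \cite[Theorem 1.4]{CXZ26}. On the way to Theorem~\ref{thm 1.2} we show that on surfaces this holds for every homeomorphism (Proposition~\ref{prop 4.2}). We do not know whether it holds for $C^1$ diffeomorphisms when $m\geq3$.

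The counting argument behind Theorem~\ref{thm 1.1} also answers a question about ordinary entropy. A \emph{symbolic extension} of $f$ is a subshift $(\Sigma,\sigma)$ on a finite alphabet with a continuous factor map $\pi:\Sigma\to M$, and $h_{sex}(f)$ is the infimum of the topological entropies of such subshifts. Put $R(f)=\lim_n\frac1n\log^+\|Df^n\|_\infty$. Downarowicz and Newhouse \cite[Conjecture 1.2]{DN05} conjectured that
\begin{equation}\label{equ 1.3}
h_{sex}(f)\leq\frac{km}{k-1}R(f)
\end{equation}
for every $C^k$ map with $k\geq2$. This was proved in dimension one by Downarowicz and Maass \cite{DM09}, on surfaces by Burguet \cite{Bur11,Bur12}, and for three-dimensional diffeomorphisms by Burguet and Liao \cite{BL21}. Recently Luo and Yang \cite{LY26} proved it in every dimension for $1<k\leq2$. In particular they settled the existence of symbolic extensions, but their estimate does not improve when $k>2$. We obtain the whole range.

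\begin{theorem}\label{thm 1.3}
Let $k>1$ and let $f:M\to M$ be a $C^k$ map.
\begin{enumerate}
\item The function $\mu\mapsto h_\mu(f)+\X^+(f,\mu)/(k-1)$ is upper semicontinuous on $\mathcal M_f(M)$, and
\[
\limsup_{\nu\to\mu}h_\nu(f)\leq h_\mu(f)+\frac{\X^+(f,\mu)-h_\mu(f)}{k}.
\]
\item There is a symbolic extension $\pi:(\Sigma,\sigma)\to(M,f)$ such that, for every $\mu\in\mathcal M_f(M)$,
\[
\max\{h_{\tilde\mu}(\sigma):\tilde\mu\in\mathcal M_\sigma(\Sigma),\ \pi_*\tilde\mu=\mu\}=h_\mu(f)+\frac{\X^+(f,\mu)}{k-1}.
\]
Hence $h_{sex}(f)\leq h_{top}(f)+mR(f)/(k-1)$, and \eqref{equ 1.3} holds.
\end{enumerate}
\end{theorem}

For $k\leq2$ this theorem is contained in \cite{LY26}. For general $k$, Bai, Lin and Tian \cite{BLT26} bounded the loss of semicontinuity for diffeomorphisms by $\X^+_{\max}(f,\mu)/k$ times the unstable dimension of the approximating measures. They also obtained a bound with the factor $1/(k-1)$ when that dimension is one.

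We now describe the proof. Orbits of length $n$ are the zeros of a map defined on $\R^{m(n+1)}$. The small singular values of its derivative were used to bound local entropy by Luo and Yang \cite{LY26}, who approximate this map linearly. We use these singular values to cut time into intervals on which the orbit equation reduces to a bounded number of variables. There we apply polynomial approximation and the semialgebraic tools of Yomdin and Gromov. We find that if the orbits branch in $i$ directions at a scale $\tau$, then they can be deformed in $i$ directions by an amount $t$ at the price of an error of about $\tau^{k-1}t$. Adding up over all scales, a branching by a factor $W$ surrounds an orbit with about $W^{k-1}$ distinct pseudo-orbits. A volume argument in the spirit of Ruelle's inequality bounds the total number of pseudo-orbits, and H\"older's inequality then produces the exponent $1/k$.

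Section~\ref{sec 2} contains this counting argument, for sequences of maps of $\R^m$. In Section~\ref{sec 3} we transfer it to manifolds and prove Theorems~\ref{thm 1.1} and~\ref{thm 1.3}. Section~\ref{sec 4} gives the lower bound on surfaces and the examples for Theorem~\ref{thm 1.2}.

\section{Counting orbits of a sequence of $C^k$ maps}\label{sec 2}

\subsection{The counting estimate}
Fix $k>1$. Write $k=q+\alpha$ with $q\in\mathbb N$ and $0<\alpha\leq1$, and put $\alpha'=\min\{1,k-1\}$. For a map $G$ on a convex subset of a Euclidean space, let $[G]_k$ be the maximum of $\sup\|D^iG\|$, $1\leq i\leq q$, and of the $\alpha$-H\"older constant of $D^qG$. Then $DG$ is $\alpha'$-H\"older with constant $[G]_k$. For a linear map $B$ between $m$-dimensional Euclidean spaces, with singular values $\sigma_1\geq\dots\geq\sigma_m$, we write
\[
\ext B=\max_{0\leq i\leq m}\|\wedge^iB\|=\prod_{i=1}^m\max\{1,\sigma_i\}.
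\]

Let $L\geq1$ and let $g_0,\dots,g_{n-1}:\R^m\to\R^m$ satisfy $[g_j]_k\leq L$. For $x=(x_0,\dots,x_n)\in(\R^m)^{n+1}$, define
\[
\Delta_j(x)=x_{j+1}-g_j(x_j),\qquad 0\leq j<n.
\]
We call $z$ an \emph{orbit} if $\Delta_j(z)=0$ for all $j$. In that case we put
\[
\Lambda(z)=\prod_{j=0}^{n-1}\ext{Dg_j(z_j)},\qquad
\Lambda_*(z)=\ext{\bigl(Dg_{n-1}(z_{n-1})\cdots Dg_0(z_0)\bigr)},
\]
so that $1\leq\Lambda_*\leq\Lambda\leq L^{mn}$. On finite sequences of vectors, $|x|$ is the Euclidean norm and $\|x\|=\max_j|x_j|$. Diameters and separation of sequences refer to $\|\cdot\|$.

\begin{proposition}\label{prop 2.1}
There is $C=C(m,k)$ with the following property. For every $L\geq1$ and $0<\gamma\leq1$ there is $\delta>0$ such that the following holds for all $n\geq1$, all $g_j$ as above and all $0<\epsilon\leq\delta$. Let $E$ be a nonempty $\epsilon$-separated set of orbits with $\|z\|\leq1$, and suppose that $E$ is covered by $N$ sets of diameter at most $\delta$. Then
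\begin{align}
\#E&\leq C^n\epsilon^{-m-\gamma}\,N^{1-1/k}\,\max_{z\in E}\Lambda(z)^{1/k},\label{equ 2.1}\\
\#E&\leq C^n\epsilon^{-m-\gamma}\,N\,\max_{z\in E}\bigl(\Lambda(z)/\Lambda_*(z)\bigr)^{1/(k-1)}.\label{equ 2.2}
\end{align}
\end{proposition}

It is essential that $C$ does not depend on $L$. The proof needs three lemmas.

\subsection{Sublevel sets of polynomial maps}
We use two known results. In both, the constants are independent of the coefficients of the polynomials.

\begin{itemize}
\item \emph{The Yomdin--Gromov algebraic lemma} \cite{Yom87,Gro87,Bur08}. Let $P:\R^a\to\R^b$ be a polynomial map of degree at most $q$, let $K\geq1$, and put
\[
S(P)=\{u\in\R^a:|u|\leq1,\ |P(u)|\leq1\}.
\]
Then $S(P)$ is the union of the images of at most $C(a,b,q,K)$ maps $\phi:(0,1)^a\to S(P)$ of class $C^{K+1}$, such that all partial derivatives of $\phi$ and $P\circ\phi$ of orders $1,\dots,K+1$ are bounded by $1$. (This is the algebraic lemma applied to the graph of $P$ over $S(P)$.)

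\item \emph{Yomdin's quantitative Sard theorem} \cite{Yom83}, \cite[Chapter 7]{YC04}. Let $p:\R^a\to\R^a$ be a polynomial map of degree at most $K$, and let $\lambda_1\geq\dots\geq\lambda_a\geq0$. Consider the points $x$ of a ball of radius $R$ at which $\sigma_j(Dp(x))\leq\lambda_j$ for all $j$. Their image under $p$ is covered by at most $C(a,K)\sum_{j=0}^a\lambda_1\cdots\lambda_j(R/\rho)^j$ sets of diameter $\rho$.
\end{itemize}

The first lemma attaches to each point of $S(P)$ a number of directions in which $P$ varies slowly, and shows that points with few such directions are rare.

\begin{lemma}\label{lem 2.2}
Given $A\in\mathbb N$, $B\geq1$ and $\gamma>0$, the following holds for all sufficiently small $\rho>0$. Let $P:\R^a\to\R^b$ be a polynomial map of degree at most $q$, with $a,b\leq A$ and $\|D^iP(0)\|\leq\rho^{-B}$ for $1\leq i\leq q$. Then there is a function $\iota:S(P)\to\{0,\dots,a\}$ such that:
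\begin{enumerate}
\item[(a)] for each $i$, the set $\{\iota=i\}$ is covered by at most $\rho^{-i-\gamma}$ sets of diameter at most $\rho$;
\item[(b)] for $u\in S(P)$, $0<t\leq\rho^3$ and $t'>0$, there is a $t'$-separated set of at least $\rho^\gamma(t/t')^{\iota(u)}$ points $u'\in\R^a$ with
\[
|u'-u|\leq t,\qquad |P(u')-P(u)|\leq t/\rho.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Fix an integer $K\geq\max\{2,B,2A/\gamma\}$ and apply the algebraic lemma. In this proof $C$ denotes constants depending only on $A,q,K$. For each $u\in S(P)$ choose one of the maps $\phi$ and a point $x$ with $\phi(x)=u$. Let $\iota(u)$ be the number of singular values of $D\phi(x)$ that exceed $\rho$.

(a) Divide $(0,1)^a$ into at most $C\rho^{-a/K}$ cubes of side at most $\rho^{1/K}$. On such a cube, the Taylor polynomial $p$ of $\phi$ of order $K$ at the center satisfies
\[
|\phi-p|\leq C\rho^{1+1/K}\leq\rho/4,\qquad\|D\phi-Dp\|\leq C\rho.
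\]
If $\iota(u)=i$, then at the chosen point $\sigma_j(Dp)\leq C$ for $j\leq i$ and $\sigma_j(Dp)\leq C\rho$ for $j>i$. By the quantitative Sard theorem, the values of $p$ at such points are covered by $C\rho^{-i}$ sets of diameter $\rho/2$. Summing over the cubes and the maps $\phi$, we cover $\{\iota=i\}$ by $C\rho^{-i-a/K}\leq\rho^{-i-\gamma}$ sets of diameter at most $\rho$.

(b) Let $u=\phi(x)$ and $i=\iota(u)$. Since $x$ may be close to the boundary of the cube, we replace $h\mapsto\phi(x+h)$ by its Taylor polynomial $\hat\phi(h)$ of order $K$. Up to order $K$, the derivatives of $P\circ\hat\phi$ at $0$ are those of $P\circ\phi$ at $x$. Its derivatives of order $K+1$ are at most $C\rho^{-B}$ for $|h|\leq1$. Hence
\[
|P(\hat\phi(h))-P(u)|\leq C|h|+C\rho^{-B}|h|^{K+1}\leq C|h|\qquad(|h|\leq\rho).
\]
Let $e_1,\dots,e_i$ be orthonormal right singular vectors of $D\phi(x)$ for its singular values $\sigma_1,\dots,\sigma_i>\rho$. For $\xi\in\R^i$ put $h(\xi)=\sum_j\xi_je_j/\sigma_j$, so that $|h(\xi)|\leq|\xi|/\rho$. The derivative of $\hat\phi\circ h$ at $0$ is an isometric embedding, and on $|\xi|\leq\rho^3$ this derivative varies by at most $C\rho\leq1/2$. Thus $\hat\phi\circ h$ is $2$-bi-Lipschitz there. For a suitable $C$, all points $u'=\hat\phi(h(\xi))$ with $|\xi|\leq t/C$ satisfy the two inequalities in (b). This ball contains a $2t'$-separated set of at least $(t/(2Ct'))^i\geq\rho^\gamma(t/t')^i$ points, and we take its image.
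\end{proof}

\subsection{One scale on one interval of time}
For an interval of integers $I\subset\{0,\dots,n\}$, let $\Delta_I$ be the map on $(\R^m)^I$ whose components are the $\Delta_j$ with $j,j+1\in I$. For the Euclidean norms, $[\Delta_I]_k\leq L+1$ whatever the length of $I$. Given an orbit $z$, the linear map $T_I=D\Delta_I(z|_I)$ is surjective and has an $m$-dimensional kernel.

Let $0<\theta<1$ and $A\in\mathbb N$. To a scale $0<\tau<1$ we attach the number $\kappa=\tau^{\theta^2}$. Let $\nu(I)$ be the number of nonzero singular values of $T_I$ that are at most $\kappa$, with multiplicity. We call $I$ \emph{$(z,\tau)$-admissible} if
\[
\#I\leq1/\kappa\quad\text{and}\quad\nu(I)\leq A.
\]

\begin{lemma}\label{lem 2.3}
There are $c\geq1$ and $\theta_0>0$, depending only on $k$, with the following property. Let $0<\theta\leq\theta_0$, and let $\tau$ be sufficiently small in terms of $\theta,A,L,m,k$. Suppose that $z$ is an orbit and $I$ is $(z,\tau)$-admissible, and put
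\[
Z=\{y\in(\R^m)^I:\|y-z|_I\|\leq2\tau,\ \|\Delta_I(y)\|\leq\tau^k\}.
\]
Then there is a function $\iota:Z\to\{0,\dots,A+m\}$ such that:
\begin{enumerate}
\item[(a)] for each $i$, the set $\{\iota=i\}$ is covered by at most $\kappa^{-1}(\kappa^{-c}\tau^{-\theta})^i$ sets of diameter at most $\tau^{1+\theta}/2$;
\item[(b)] for $y\in Z$, $0<t\leq\tau^{1+6\theta}$ and $t'>0$, there is a $t'$-separated set of at least $\kappa(\kappa^ct/t')^{\iota(y)}$ points $y'\in(\R^m)^I$ with
\[
\|y'-y\|\leq t,\qquad\|\Delta_I(y')-\Delta_I(y)\|\leq\tau^{k-1-2\theta}t.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We write $z$ for $z|_I$. Note that $\|x\|\leq|x|\leq\kappa^{-1/2}\|x\|$ on $(\R^m)^I$.

\step{1}{We reduce the orbit equation to boundedly many variables.}

Let $V$ be the span of the eigenvectors of $T_I^*T_I$ with eigenvalue at most $\kappa^2$, and let $U=T_I(V^\perp)$. Then $T_I(V)\perp U$, $\dim V\leq A+m$ and $\dim U^\perp\leq A$. Using orthogonal projections, define
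\[
\Gamma(x)=\bigl(\pi_V(x-z),\ \pi_U\Delta_I(x)\bigr)\in V\times U.
\]
We have $\Gamma(z)=0$, and $D\Gamma(z)=\mathrm{id}_V\oplus T_I|_{V^\perp}$ has an inverse of norm at most $1/\kappa$. On the ball $|x-z|\leq\kappa^{2/\alpha'}$ we have $\|D\Gamma(x)-D\Gamma(z)\|\leq(L+2)\kappa^2\leq\kappa/2$. So $\Gamma$ is injective on this ball, and its image contains the ball of radius $\kappa^{1+2/\alpha'}/2$ about $0$. On the latter ball the inverse $\Theta$ satisfies $\|D\Theta\|\leq2/\kappa$. Differentiating $D\Theta=(D\Gamma\circ\Theta)^{-1}$ repeatedly, and absorbing powers of $L$ into powers of $1/\kappa$, we get
\[
[\Theta]_k\leq\kappa^{-c_1},\qquad[\Delta_I\circ\Theta]_k\leq\kappa^{-c_1}
\]
with $c_1=c_1(k)\geq1$. These estimates involve only operator norms, so they do not depend on $\#I$. Put $G=\pi_{U^\perp}\circ\Delta_I\circ\Theta$. Then
\[
\Delta_I(\Theta(v,w))=w+G(v,w).
\]

Set
\[
c=c_1+3,\qquad R=\tau/\kappa,\qquad H=\kappa^{-c_1-1},\qquad\rho=\kappa^c\tau^\theta.
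\]
We choose $\theta_0$ so small that $(k+c)\theta<1$, $\theta^2(2+2/\alpha')<1$ and $(1-\theta^2)(k-1)\geq2\theta$. Then
\[
R^{k-1}\leq\tau^{2\theta}\leq\rho\leq\tau^\theta.
\]
Moreover, $Z$ lies in the ball where $\Gamma$ is injective, and $\Theta(v,w)$ is defined for $|v|\leq2R$, $|w|\leq R^k$. Let $P_0$ be the Taylor polynomial of $G(\cdot,0)$ of order $q$ at $0$. For such $(v,w)$, Taylor's formula and the inequality $k\alpha'\geq k-1$ give
\begin{equation}\label{equ 2.3}
|G(v,w)-P_0(v)|\leq\tfrac12HR^k,\qquad\|D_vG(v,w)-DP_0(v)\|\leq HR^{k-1}.
\end{equation}

\step{2}{We apply Lemma~\ref{lem 2.2}.}

Let $P(u)=P_0(Ru)/(HR^k)$. Then $\|D^iP(0)\|\leq\tau^{-k}\leq\rho^{-k/\theta}$, so Lemma~\ref{lem 2.2} applies with $B=k/\theta$ and $\gamma=\theta/2$. Note that $\rho^\gamma\geq\kappa$. If $y\in Z$ and $\Gamma(y)=(v,w)$, then $|v|\leq R$, and both $|w|$ and $|G(v,w)|$ are at most $|\Delta_I(y)|\leq R^k$. By \eqref{equ 2.3}, $u=v/R$ belongs to $S(P)$. We define $\iota(y)=\iota(u)$.

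If the points $u$ of two elements of $Z$ are within $\rho$ of each other, then these elements are within
\[
\kappa^{-c_1}(R\rho+2R^k)\leq3\kappa^{-c_1}R\rho=3\kappa^2\tau^{1+\theta}\leq\tau^{1+\theta}/2.
\]
Thus (a) follows from Lemma~\ref{lem 2.2}(a).

For (b), apply Lemma~\ref{lem 2.2}(b) at $u$ with $\tilde t=\kappa^{c_1}t/R\leq\rho^3$ and $\tilde t'=t'/\tau$. We obtain at least $\kappa(\kappa^ct/t')^{\iota(y)}$ points $u'$, and we put $y'=\Theta(Ru',w)$. Then $|y'-y|\leq\kappa^{-c_1}R\tilde t=t$. Since $\pi_V(y'-z)=Ru'$, two distinct points $y'$ are at $\|\cdot\|$-distance at least $\kappa^{1/2}R\tilde t'\geq t'$. Finally, by \eqref{equ 2.3},
\begin{align*}
|\Delta_I(y')-\Delta_I(y)|&=|G(Ru',w)-G(Ru,w)|
\leq HR^k\bigl(|P(u')-P(u)|+|u'-u|\bigr)\\
&\leq2HR^k\tilde t/\rho=2\kappa^{-k-c}\tau^{k-1-\theta}t\leq\tau^{k-1-2\theta}t.\qedhere
\end{align*}
\end{proof}

\subsection{Cutting time into admissible intervals}
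We use the scales
\[
\tau_l=\tau_0^{(1+\theta)^l},\qquad\kappa_l=\tau_l^{\theta^2}.
\]
A set $\mathcal C\subset\{0,\dots,n-1\}$ divides $\{0,\dots,n\}$ into $\#\mathcal C+1$ intervals, by cutting between $j$ and $j+1$ for each $j\in\mathcal C$.

\begin{lemma}\label{lem 2.4}
Given $\theta$ and $L$, there is $A\in\mathbb N$ such that the following holds for all sufficiently small $\tau_0$ and all $n,\ell\geq1$. For every orbit $z$ there are sets $\mathcal C_0\supset\mathcal C_1\supset\dots\supset\mathcal C_{\ell-1}$ such that the intervals determined by $\mathcal C_l$ are $(z,\tau_l)$-admissible and
\begin{equation}\label{equ 2.4}
\sum_{l<\ell}\#\mathcal C_l\,\log(1/\tau_l)\leq n.
\end{equation}
The number of nested families satisfying \eqref{equ 2.4} is at most $(2e)^n$.
\end{lemma}

\begin{proof}
Write $\nu_l$ for the function $\nu$ at the scale $\tau_l$. The number $\nu_l(I)+m$ is the largest dimension of a subspace on which $|T_I\xi|\leq\kappa_l|\xi|$. If $I,I'$ are disjoint adjacent intervals, then $T_{I\cup I'}$ is obtained from $T_I\oplus T_{I'}$ by adding $m$ rows. This lowers that dimension by at most $m$ and does not raise it. Hence
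\begin{equation}\label{equ 2.5}
\nu_l(I)+\nu_l(I')\leq\nu_l(I\cup I')\leq\nu_l(I)+\nu_l(I')+m.
\end{equation}
Single points have $\nu_l=0$. In particular, they are admissible, and so is every subinterval of an admissible interval.

Let $A\geq2m$. Going from left to right, divide $\{0,\dots,n\}$ into $(z,\tau_l)$-admissible intervals, each as long as possible, and let $\mathcal C_l'$ be the set of cuts. By \eqref{equ 2.5}, every interval $I$ except the last has $\#I\geq1/(2\kappa_l)$ or $\nu_l(I)\geq A/2$. With $\bar\nu_l=\nu_l(\{0,\dots,n\})$, it follows that
\[
\#\mathcal C_l'\leq4n\kappa_l+2\bar\nu_l/A.
\]
The matrix $T=T_{\{0,\dots,n\}}$ has a unitriangular maximal minor. So the product of its $mn$ nonzero singular values $\sigma_i$ is at least $1$. Each is at most $L+1$, and therefore $\sum_i\log^+(1/\sigma_i)\leq mn\log(L+1)$. Also,
\begin{equation}\label{equ 2.6}
\sum_{l\leq l'}\log(1/\tau_l)\leq\frac2\theta\log(1/\tau_{l'}).
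\end{equation}
Apply this for each $i$, with $l'$ the last index such that $\kappa_{l'}\geq\sigma_i$, if there is one. We get
\[
\sum_l\bar\nu_l\log(1/\tau_l)\leq2\theta^{-3}mn\log(L+1).
\]
Now put $\mathcal C_l=\bigcup_{l\leq l'<\ell}\mathcal C'_{l'}$. The resulting intervals are admissible, and by \eqref{equ 2.6} the left side of \eqref{equ 2.4} is at most
\[
\frac{8n}\theta\Bigl(\sum_{l\geq0}\kappa_l\log(1/\tau_l)+\frac{m\log(L+1)}{A\theta^3}\Bigr).
\]
This is at most $n$ if $A$ is large and $\tau_0$ is small.

For $j\in\mathcal C_0$, let $l(j)$ be the largest $l$ with $j\in\mathcal C_l$. A nested family is determined by $\mathcal C_0$ and $l(\cdot)$, and \eqref{equ 2.4} implies
\begin{equation}\label{equ 2.7}
\prod_{j\in\mathcal C_0}\tau_{l(j)}\geq e^{-n}.
\end{equation}
The sum of these products over all nested families is at most $(1+\sum_l\tau_l)^n\leq2^n$. This proves the last assertion.
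\end{proof}

\subsection{Proof of the counting estimate}

\begin{proof}[Proof of Proposition~\ref{prop 2.1}]
In this proof $C$ denotes constants depending only on $m$ and $k$. With $c$ from Lemma~\ref{lem 2.3}, define $\beta$ and $k'$ by
\[
\beta=k-1-3\theta,\qquad(k'-1)(1+c\theta)=\frac\beta{1+\theta}-(c+1)\theta.
\]
Then $k'<k$, and $k'\to k$ as $\theta\to0$. Fix $0<\theta\leq\min\{\theta_0,1/2\}$ so small that $k'-1\geq(k-1)/2$ and
\begin{equation}\label{equ 2.8}
\max\Bigl\{2\theta+\frac{m(k+3\theta)}{k'},\ \frac{2\theta k'+m\beta}{k'-1}\Bigr\}\leq m+\gamma,
\qquad L^{\frac m{k'-1}-\frac m{k-1}}\leq2.
\end{equation}
Next take $A$ from Lemma~\ref{lem 2.4}. Finally take $\tau_*$ so small that Lemmas~\ref{lem 2.3} and~\ref{lem 2.4}, and the finitely many smallness conditions below, hold whenever $\tau_0\leq\tau_*$. These conditions involve only $\theta,A,L,m,k$. Put $\delta=\tau_*^2$.

Given $\epsilon\leq\delta$, let $\ell$ be the least positive integer for which $\tau_0:=(\epsilon/2)^{(1+\theta)^{-\ell}}$ is at least $\delta$. Then $\delta\leq\tau_0\leq\tau_*$ and $\tau_\ell=\epsilon/2$. By Lemma~\ref{lem 2.4}, at the cost of a factor $(2e)^n$ in $\#E$, we may assume that the same family $(\mathcal C_l)_{l<\ell}$ works for all $z\in E$. We call the intervals determined by $\mathcal C_l$ the intervals \emph{of level $l$}. Put
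\[
w_l=\kappa_l^{-c}\tau_l^{-\theta},\qquad\Xi=\prod_{l<\ell}\kappa_l^{-2(\#\mathcal C_l+1)}.
\]
By \eqref{equ 2.4} and $\sum_{l<\ell}\log(1/\tau_l)\leq\theta^{-1}\log(1/\tau_\ell)$, we have
\begin{equation}\label{equ 2.9}
\Xi\leq e^n\tau_\ell^{-2\theta}.
\end{equation}

\step{1}{We assign a weight to each orbit.}

We construct successively finer partitions $\mathcal Q_0,\dots,\mathcal Q_\ell$ of $E$ such that the cells of $\mathcal Q_l$ have diameter at most $\tau_l$. By hypothesis we can take $\#\mathcal Q_0\leq N$. Let $Q\in\mathcal Q_l$ with $l<\ell$, and choose $z^Q\in Q$. For each interval $I$ of level $l$, Lemma~\ref{lem 2.3} at the orbit $z^Q$ and the scale $\tau_l$ gives a set $Z_{Q,I}$ and a function $\iota_{Q,I}$. For $z\in Q$ we have $z|_I\in Z_{Q,I}$, and we define
\begin{equation}\label{equ 2.10}
i_{l,I}(z)=\min\{\iota_{Q,I}(y):y\in Z_{Q,I},\ \|y-z|_I\|\leq\tau_{l+1}/4\}.
\end{equation}
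By Lemma~\ref{lem 2.3}(a), the points $z|_I$ with $z\in Q$ and $i_{l,I}(z)=i$ can be divided into at most $\kappa_l^{-1}w_l^i$ classes of diameter at most $\tau_{l+1}$. We subdivide $Q$ according to the value $i_{l,I}(z)$ and the class of $z|_I$, for all $I$ at once. This defines $\mathcal Q_{l+1}$.

The function $D_l=\sum_Ii_{l,I}$ is constant on each cell of $\mathcal Q_{l+1}$, and
\[
\sum_{Q'\in\mathcal Q_{l+1},\,Q'\subset Q}w_l^{-D_l(Q')}\leq\prod_I\frac{A+m+1}{\kappa_l}\leq\kappa_l^{-2(\#\mathcal C_l+1)}.
\]
The cells of $\mathcal Q_\ell$ are single points, because $\tau_\ell<\epsilon$. Therefore the weights $W(z)=\prod_{l<\ell}w_l^{D_l(z)}$ satisfy
\begin{equation}\label{equ 2.11}
\sum_{z\in E}W(z)^{-1}\leq N\,\Xi.
\end{equation}

\step{2}{We construct many pseudo-orbits near each orbit.}

Let $0<\eta\leq\tau_\ell^{k+3\theta}$; note that the weights do not depend on $\eta$. Put $t_l=\eta\tau_l^{-\beta}$ for $-1\leq l\leq\ell$. Since $\tau_*$ is small,
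\[
\eta\leq t_{l-1}\leq t_l/2,\qquad t_l\leq\tau_\ell^{1+6\theta}\leq\tau_\ell/4,\qquad\sum_{l\geq0}\tau_l^\theta\leq1.
\]
Fix $z\in E$. Starting from $y=z$, we modify $y$ at the levels $l=\ell-1,\dots,0$, in this order. The modification at level $l$ will move $y$ by at most $t_l$, and will change each $\Delta_j(y)$ with $j\notin\mathcal C_l$ by at most $\eta\tau_l^\theta$.

Suppose that we have reached level $l$, and let $Q\in\mathcal Q_l$ contain $z$. Then $\|y-z\|\leq t_\ell\leq\tau_{l+1}/4$. Since the sets of cuts are nested, $|\Delta_j(y)|\leq\eta\leq\tau_l^k$ for $j\notin\mathcal C_l$. So for each interval $I$ of level $l$ we have $y|_I\in Z_{Q,I}$, and $\iota_{Q,I}(y|_I)\geq i_{l,I}(z)$ by \eqref{equ 2.10}. Apply Lemma~\ref{lem 2.3}(b) to $y|_I$ with $t=t_l$ and $t'=5t_{l-1}$. The change in $\Delta_I$ is at most $\tau_l^{k-1-2\theta}t_l=\eta\tau_l^\theta$, as required. By the definition of $k'$,
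\[
\frac{\kappa_l^ct_l}{5t_{l-1}}\geq\frac{\kappa_l^{c+1}t_l}{t_{l-1}}=w_l^{k'-1}\geq1.
\]
Choosing independently on all intervals of level $l$, we get a $5t_{l-1}$-separated set of at least $\kappa_l^{\#\mathcal C_l+1}w_l^{(k'-1)D_l(z)}$ possible modifications of $y$.

Let $Y(z)$ be the set of all points obtained after level $0$. The modifications below level $l$ move a point by at most $2t_{l-1}$ in total. So two sequences of choices that first differ at level $l$ end at least $t_{l-1}\geq\eta$ apart. Thus $Y(z)$ is $\eta$-separated, it lies within $t_\ell$ of $z$, and
\begin{equation}\label{equ 2.12}
\#Y(z)\geq\Xi^{-1}W(z)^{k'-1}.
\end{equation}
For distinct $z\in E$, these sets are at least $\epsilon-2t_\ell\geq\eta$ apart.

Let $y\in Y(z)$. If $j\notin\mathcal C_0$, then $|\Delta_j(y)|\leq\eta$. If $j\in\mathcal C_0$, the levels above $l(j)$ contribute at most $\eta$ to $|\Delta_j(y)|$, and the remaining levels contribute at most $2(L+1)t_{l(j)}$. Define $\omega_j=2$ for $j\notin\mathcal C_0$ and $\omega_j=\tau_{l(j)}^{-k}$ for $j\in\mathcal C_0$. Using \eqref{equ 2.7}, we obtain
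\begin{equation}\label{equ 2.13}
|\Delta_j(y)|\leq(\omega_j-1)\eta\quad(0\leq j<n),\qquad\prod_{j<n}\omega_j\leq C^n.
\end{equation}

\step{3}{We compare volumes.}

Let $\Omega(z)$ be the set of $\xi\in(\R^m)^{n+1}$ with $\|\xi\|\leq\eta/3$ and $|Dg_j(z_j)\xi_j|\leq\eta/3$ for all $j<n$. It contains a product of ellipsoids, which shows that
\[
\operatorname{vol}\Omega(z)\geq C^{-n}\eta^{m(n+1)}/\Lambda(z).
\]
The sets $y+\Omega(z)$, for $z\in E$ and $y\in Y(z)$, are pairwise disjoint. For $\xi\in\Omega(z)$,
\[
|\Delta_j(y+\xi)-\Delta_j(y)|\leq|\xi_{j+1}|+|Dg_j(z_j)\xi_j|+L(2t_\ell)^{\alpha'}|\xi_j|\leq\eta.
\]
By \eqref{equ 2.13}, every $x\in Y(z)+\Omega(z)$ therefore satisfies
\begin{equation}\label{equ 2.14}
\|x-z\|\leq2t_\ell,\qquad|\Delta_j(x)|\leq\omega_j\eta\quad(0\leq j<n).
\end{equation}

To prove \eqref{equ 2.1}, take $\eta=\tau_\ell^{k+3\theta}$. The map $x\mapsto(x_0,\Delta_0(x),\dots,\Delta_{n-1}(x))$ is a triangular, volume-preserving bijection. Hence the set where $|x_0|\leq2$ and $|\Delta_j(x)|\leq\omega_j\eta$ for all $j$ has volume at most $C^n\eta^{mn}$. It contains all the sets $Y(z)+\Omega(z)$. With \eqref{equ 2.12}, this gives
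\[
\sum_{z\in E}W(z)^{k'-1}\leq C^n\,\Xi\,\tau_\ell^{-m(k+3\theta)}\max_E\Lambda.
\]
By H\"older's inequality and \eqref{equ 2.11},
\begin{align*}
\#E&\leq\Bigl(\sum_{z\in E}W(z)^{-1}\Bigr)^{1-1/k'}\Bigl(\sum_{z\in E}W(z)^{k'-1}\Bigr)^{1/k'}\\
&\leq C^n\,\Xi\,\tau_\ell^{-m(k+3\theta)/k'}N^{1-1/k'}\max_E\Lambda^{1/k'}.
\end{align*}
Now \eqref{equ 2.1} follows from \eqref{equ 2.8}, \eqref{equ 2.9}, $k'<k$ and $\Lambda\leq L^{mn}$.

To prove \eqref{equ 2.2}, fix $z\in E$ and take $\eta$ so small that $L(2t_\ell)^{1+\alpha'}\leq\eta$. This is possible because $t_\ell$ is proportional to $\eta$. Let $T$ be the derivative of $(\Delta_j)_{j<n}$ at $z$. If $x=z+\xi$ satisfies \eqref{equ 2.14}, then $\|\xi\|\leq2t_\ell$ and $|(T\xi)_j|\leq2\omega_j\eta$. We use the volume-preserving coordinates $(\xi_0,T\xi)$. When $T\xi$ is fixed, $\xi_n=B\xi_0+b$, where $B=Dg_{n-1}(z_{n-1})\cdots Dg_0(z_0)$ and $b$ is constant. The conditions $|\xi_0|\leq2t_\ell$ and $|B\xi_0+b|\leq2t_\ell$ confine $\xi_0$ to a box of volume $(4t_\ell)^m/\Lambda_*(z)$. So the set defined by \eqref{equ 2.14} has volume at most $C^nt_\ell^m\eta^{mn}/\Lambda_*(z)$. With \eqref{equ 2.12}, this gives
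\[
W(z)^{k'-1}\leq C^n\,\Xi\,\tau_\ell^{-m\beta}\Lambda(z)/\Lambda_*(z).
\]
By \eqref{equ 2.11}, $\#E\leq N\,\Xi\max_EW$. Using \eqref{equ 2.8} and \eqref{equ 2.9} as before, we obtain \eqref{equ 2.2}.
\end{proof}

\section{Upper bounds on the whole manifold and symbolic extensions}\label{sec 3}

\subsection{The upper bound for PS entropy}
Let $f:M\to M$ be a $C^k$ map with $k>1$, and put $\Psi_p(x)=\log\ext{D_xf^p}$. These functions are continuous, nonnegative and subadditive. By the multiplicative ergodic theorem,
\begin{equation}\label{equ 3.1}
\X^+(f,\mu)=\lim_{p\to\infty}\frac1p\int\Psi_p\dd\mu=\inf_p\frac1p\int\Psi_p\dd\mu.
\end{equation}
We apply Proposition~\ref{prop 2.1} to $f^p$, so that the factor $C^n$ becomes negligible as $p\to\infty$.

\begin{proposition}\label{prop 3.1}
There is $C_0=C_0(M,k)$ such that for every $p\geq1$ and $0<\gamma\leq1$ there are $\delta>0$ and $C'>0$, depending also on $f$, with the following property. Let $n\geq1$, and let a nonempty set $X\subset M$ be covered by $N$ sets of $d_n$-diameter at most $\delta$. Put
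\[
a=\sup_{x\in X}\frac1p\sum_{t=0}^{n-1}\Psi_p(f^tx),\qquad b=\inf_{x\in X}\Psi_n(x).
\]
Then, for $0<\epsilon\leq\delta$,
\begin{align*}
\log s_n(X,\epsilon)\leq{}&\min\Bigl\{\Bigl(1-\frac1k\Bigr)\log N+\frac ak,\ \log N+\frac{a-b}{k-1}\Bigr\}\\
&+(m+\gamma)\log\frac1\epsilon+\frac{C_0n}p+C'.
\end{align*}
\end{proposition}

\begin{proof}
Fix, independently of $f$, finitely many smooth bi-Lipschitz charts $\chi_1,\dots,\chi_{n_0}$ onto $B(0,2)\subset\R^m$ such that the sets $V_i=\chi_i^{-1}(\overline B(0,1))$ cover $M$. For $1\leq t\leq p$, the map $\chi_{i'}\circ f^t\circ\chi_i^{-1}$ is defined near the compact set $\chi_i(V_i\cap f^{-t}V_{i'})$. Multiply it by a cutoff function equal to $1$ near that set. We obtain finitely many compactly supported maps $g:\R^m\to\R^m$, all with $[g]_k\leq L$ for some $L=L(f,p)$.

Take a $d_n$-separated subset of $X$ realizing $s_n(X,\epsilon)$. For each of its points $x$ there is a residue class modulo $p$ such that the sum of $\Psi_p(f^tx)$ over the times $0\leq t<n$ in that class is at most $a$. At the cost of a factor $p$, we assume that the class is the same for all $x$. Let $0=t_0<\dots<t_{n'}=n$ list these times together with $0$ and $n$. Then $n'\leq n/p+2$, all gaps are at most $p$, and only the first and the last can be shorter than $p$. At the cost of a further factor $n_0^{n'+1}$, we assume that $f^{t_j}x\in V_{i_j}$, with indices $i_j$ independent of $x$.

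The sequences $z=(\chi_{i_j}(f^{t_j}x))_{0\leq j\leq n'}$ are orbits of a sequence of the maps $g$, and $\|z\|\leq1$. Since $f$ is Lipschitz, there is $H=H(f,p)\geq1$ such that they are $\epsilon/H$-separated and are covered by $N$ sets of diameter at most $H\delta$. Each change of chart alters $\ext{\cdot}$ by a factor depending only on $M$. Hence
\[
\log\Lambda(z)\leq a+C_Mn'+C_{f,p},\qquad\log\Lambda_*(z)\geq b-C_M.
\]
For $\delta$ small, the result follows from Proposition~\ref{prop 2.1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm 1.1}]
Fix $p$ and $\gamma$, and let $\delta$ be given by Proposition~\ref{prop 3.1}. By \cite{PS07} (see also \cite[Lemma 3.2]{CXZ26}), for every invariant measure $\mu$ and every $\delta>0$,
\[
\inf_{F\ni\mu}\limsup_{n\to\infty}\frac1n\log s_n(M_{n,F},\delta/2)\leq h_\mu(f).
\]
So there is a neighborhood $F$ of $\mu$ such that, for all large $n$, the set $M_{n,F}$ is covered by at most $e^{n(h_\mu(f)+\gamma)}$ sets of $d_n$-diameter at most $\delta$. Shrinking $F$, we may assume that $\int\Psi_p\dd\nu\leq\int\Psi_p\dd\mu+\gamma$ for all $\nu\in F$. Proposition~\ref{prop 3.1} with $X=M_{n,F}$ and $\epsilon=e^{-nr}$ gives
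\[
\overline h_\mu^{PS,r}(f,M)\leq(m+\gamma)r+\Bigl(1-\frac1k\Bigr)(h_\mu(f)+\gamma)+\frac1{kp}\Bigl(\int\Psi_p\dd\mu+\gamma\Bigr)+\frac{C_0}p.
\]
Letting $\gamma\to0$ and then $p\to\infty$, we obtain the first assertion from \eqref{equ 3.1}.

Suppose that $f$ is a diffeomorphism. As observed in \cite{CXZ26}, the map $x\mapsto f^{n-1}x$ carries the metric $d_n$ and the empirical measures of $f$ to those of $f^{-1}$. So $f$ and $f^{-1}$ have the same PS entropy. Since also $h_\mu(f^{-1})=h_\mu(f)$, applying the first assertion to both maps gives \eqref{equ 1.2}.
\end{proof}

\subsection{Semicontinuity of entropy and symbolic extensions}
We recall Katok's formula \cite{Kat80}: if $\nu$ is ergodic, then
\begin{equation}\label{equ 3.2}
h_\nu(f)=\lim_{\epsilon\to0}\liminf_{n\to\infty}\frac1n\log\min\{s_n(X,\epsilon):\nu(X)\geq1/2\}.
\end{equation}
The next proposition extends \cite[Theorem B]{LY26}, for a fixed map, to $k>2$.

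\begin{proposition}\label{prop 3.2}
For every $p\geq1$ there is $\delta_p>0$ such that, for every $\nu\in\mathcal M_f(M)$ and every finite Borel partition $\mathcal P$ of diameter at most $\delta_p$,
\[
h_\nu(f)+\frac{\X^+(f,\nu)}{k-1}\leq h_\nu(f,\mathcal P)+\frac1{(k-1)p}\int\Psi_p\dd\nu+\frac{C_0}p.
\]
\end{proposition}

\begin{proof}
Let $\delta_p$ be given by Proposition~\ref{prop 3.1} with $\gamma=1$. Each term in the inequality is the integral of its values over the ergodic decomposition, so we may assume that $\nu$ is ergodic. Fix $\zeta>0$. We use the Shannon--McMillan--Breiman theorem, Birkhoff's theorem and the subadditive ergodic theorem. For all large $n$, they give a set $X_n$ with $\nu(X_n)\geq1/2$ that meets at most $e^{n(h_\nu(f,\mathcal P)+\zeta)}$ atoms of $\bigvee_{t<n}f^{-t}\mathcal P$, and on which
\[
\sum_{t=0}^{n-1}\Psi_p\circ f^t\leq n\Bigl(\int\Psi_p\dd\nu+\zeta\Bigr),\qquad\Psi_n\geq n(\X^+(f,\nu)-\zeta).
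\]
These atoms have $d_n$-diameter at most $\delta_p$. Apply the second bound of Proposition~\ref{prop 3.1} to $X_n$, with $\epsilon$ fixed. Divide by $n$ and let $n\to\infty$. Then let $\epsilon\to0$ and $\zeta\to0$, using \eqref{equ 3.2}.
\end{proof}

We also need the symbolic extension theorem of Boyle and Downarowicz \cite{BD04}, in the form stated in \cite[Theorem 1.1]{LY26}. Let $f$ be continuous with finite topological entropy, and let $u\geq0$ be an affine upper semicontinuous function on $\mathcal M_f(M)$. Suppose that for all $\mu\in\mathcal M_f(M)$ and $\gamma>0$ there is $\delta>0$ with
\begin{equation}\label{equ 3.3}
\limsup_{\nu\to\mu}\Bigl(h_\nu(f)-\inf_{\operatorname{diam}\mathcal P<\delta}h_\nu(f,\mathcal P)+u(\nu)\Bigr)\leq u(\mu)+\gamma.
\end{equation}
Then there is a symbolic extension in which the largest entropy of an invariant lift of $\mu$ is $h_\mu(f)+u(\mu)$, for every $\mu$.

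\begin{proof}[Proof of Theorem~\ref{thm 1.3}]
The deduction from Proposition~\ref{prop 3.2} is the standard one; see \cite{DM09,Bur12,LY26}. Put $u=\X^+(f,\cdot)/(k-1)$. It is nonnegative and affine, and it is upper semicontinuous by \eqref{equ 3.1}. Given $\mu$ and $\gamma$, choose $p$ such that
\[
\frac1{(k-1)p}\int\Psi_p\dd\mu+\frac{C_0}p\leq u(\mu)+\gamma.
\]
Since $\Psi_p$ is continuous, Proposition~\ref{prop 3.2} gives \eqref{equ 3.3} with $\delta=\delta_p$. This yields the extension in (2). The two bounds on $h_{sex}(f)$ follow from $\X^+(f,\mu)\leq mR(f)$ and $h_{top}(f)\leq mR(f)$.

For (1), take a partition $\mathcal P$ of diameter less than $\delta_p$ whose atoms have $\mu$-null boundary. Then $\nu\mapsto h_\nu(f,\mathcal P)$ is upper semicontinuous at $\mu$, so
\[
\limsup_{\nu\to\mu}\bigl(h_\nu(f)+u(\nu)\bigr)\leq h_\mu(f)+u(\mu)+\gamma.
\]
As $\gamma$ is arbitrary, $h+u$ is upper semicontinuous. By Ruelle's inequality, $h_\nu(f)+u(\nu)\geq\frac k{k-1}h_\nu(f)$, which gives the remaining estimate.
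\end{proof}

\section{Lower bounds on surfaces and sharpness}\label{sec 4}

\subsection{Lower bounds for surface homeomorphisms}
In dimension two, plane topology can replace the Lyapunov charts used in \cite{CXZ26}.

\begin{lemma}\label{lem 4.1}
Let $f$ be a homeomorphism of a closed Riemannian surface $M$. There is $\delta_0>0$ such that, for all $x\in M$, $n\geq1$ and $0<\epsilon\leq\delta\leq\delta_0$,
\[
s_n\bigl(\{y:d_n(x,y)\leq\delta\},\epsilon\bigr)\geq\tfrac12(\delta/\epsilon)^2.
\]
\end{lemma}

\begin{proof}
Let $\delta_1$ be a quarter of the injectivity radius. Choose $\delta_0<\delta_1$ such that $f(\overline B(y,\delta_0))\subset B(fy,\delta_1)$ for all $y$. Fix $0<\rho\leq\delta_0$, and let $U$ be the component of $\{y:d_n(x,y)<\rho\}$ containing $x$. View $\overline U$ as a plane continuum in normal coordinates at $x$, and let $\widehat U\subset\overline B(x,\rho)$ be its union with its bounded complementary components. The boundary of a complementary component of a plane continuum is connected, so $K=\partial\widehat U$ is connected. Since $K\subset\partial U$, we have $d_n(x,\cdot)=\rho$ on $K$.

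We claim that $f^j\widehat U\subset\overline B(f^jx,\rho)$ for $0\leq j<n$. If this holds for $j-1$, then $f^j\widehat U$ is a compact subset of $B(f^jx,\delta_1)$. Its farthest point from $f^jx$ lies on its boundary $f^jK\subset\overline B(f^jx,\rho)$, and the claim follows by induction.

Pick $y\in K$ and $j<n$ with $d(f^jx,f^jy)=\rho$. The geodesic ray from $f^jx$ in the direction opposite to $f^jy$ leaves $f^j\widehat U$ at a point $f^jy'$ with $y'\in K$. Then $d_n(y,y')\geq\rho$. Since $K$ is connected, $d_n(y,\cdot)$ takes every value in $[0,\rho]$ on $K$. For $\rho=i\epsilon$, this gives $i+1$ points of $K$ that are $\epsilon$-separated in $d_n$. The union of these sets over $1\leq i\leq\delta/\epsilon$, together with $x$, is $\epsilon$-separated and has at least $\frac12(\delta/\epsilon)^2$ points.
\end{proof}

\begin{proposition}\label{prop 4.2}
Let $f$ be a homeomorphism of a closed Riemannian surface $M$, and let $\nu_j$ be ergodic measures converging to $\mu$. Then, for every $r>0$,
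\[
\underline h_\mu^{PS,r}(f,M)\geq2r+\limsup_{j\to\infty}h_{\nu_j}(f).
\]
In particular, $\underline h_\mu^{PS,r}(f,M)\geq h_\mu(f)+2r$ for every ergodic $\mu$.
\end{proposition}

\begin{proof}
Let $F$ be an open neighborhood of $\mu$, let $\nu\in F$ be ergodic, and let $\gamma>0$. There is a neighborhood $F_0$ of $\nu$ such that, for all small $\delta$ and all $n$, the closed $d_n$-ball of radius $\delta$ about any point of $M_{n,F_0}$ lies in $M_{n,F}$. By the ergodic theorem, $\nu(M_{n,F_0})\to1$. By \eqref{equ 3.2}, we may fix $\delta\leq\delta_0$ so small that $s_n(M_{n,F_0},3\delta)\geq e^{n(h_\nu(f)-\gamma)}$ for all large $n$. Apply Lemma~\ref{lem 4.1} around each point of such a separated set. For large $n$ we get
\[
s_n(M_{n,F},e^{-nr})\geq\tfrac12\delta^2e^{n(2r+h_\nu(f)-\gamma)}.
\]
Since $\nu_j\in F$ for large $j$, the result follows.
\end{proof}

\subsection{Examples attaining the upper bound}
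We use the classical mechanism of oscillating homoclinic tangencies \cite{Mis73,DN05,Buz14}. We give the construction in order to cover every real $k>1$.

\begin{example}\label{exam 4.3}
Let $k>1$ and $\lambda>4$. There is a $C^k$ diffeomorphism $f$ of $\mathbb S^2$ with a fixed point $o$, whose eigenvalues are $\lambda^{\pm1}$, such that for every $r>0$,
\[
\underline h_{\delta_o}^{PS,r}(f,\mathbb S^2)=\overline h_{\delta_o}^{PS,r}(f,\mathbb S^2)=2r+\frac{\log\lambda}k.
\]
\end{example}

\begin{proof}
Let $\mathsf A(x,y)=(\lambda x,y/\lambda)$ and $R_0=[-2,2]^2$. Let $R_1$ and $R_2$ be the closed squares of side $1/2$ centered at $(1,0)$ and $(0,1)$. Then $\mathsf A(R_1)\cap R_0=\emptyset$ and $R_2\cap\mathsf A(R_0)=\emptyset$. By the disc theorem, there is a compactly supported smooth diffeomorphism $f_0$ of $\R^2$ such that
\[
f_0=\mathsf A\ \text{ on }R_0,\qquad f_0^2(1+u,y)=(y,1-u)\ \text{ for }(1+u,y)\in R_1.
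\]

Fix a large $j_0$. For $j\geq j_0$, choose pairwise disjoint intervals $a_j+j^{-2}[-1,2]$ in $[0,1/8]$, and put $N_j=\lfloor\lambda^{j/k}j^{-4}\rfloor$. Let $\psi$ be a smooth function supported in $(-1,2)$ and equal to $1$ on $[0,1]$. Define
\[
\phi(u)=\sum_{j\geq j_0}4\lambda^{-j}\,\psi\bigl(j^2(u-a_j)\bigr)\sin\bigl(\pi N_jj^2(u-a_j)\bigr).
\]
The $j$-th term has $C^k$ norm $O(\lambda^{-j}(N_jj^2)^k)=O(j^{-2k})$. So $\phi$ is $C^k$, and it is small when $j_0$ is large. Let $\chi$ be smooth, supported in $(-1/4,1/4)$ and equal to $1$ on $[-1/8,1/8]$. Then $H(x,y)=(x+\chi(x)\phi(1-y),y)$ is a $C^k$ diffeomorphism supported in $R_2$. Put $f=H\circ f_0$, viewed as a map of $\mathbb S^2$, and let $o$ be the origin. We have $f=\mathsf A$ on $R_0$, and
\[
f^2(1+u,y)=(y+\phi(u),1-u)\qquad(0\leq u\leq1/8,\ |y|\leq1/8).
\]

Fix $j\geq j_0$. There are $N_j-1$ disjoint closed intervals $U_i\subset[0,1/8]$, each of which $\lambda^j\phi$ maps homeomorphically onto $[-1,1]$. Given any sequence $(i_t)_{t\in\mathbb Z}$ of indices, the map
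\[
(u_t)_t\longmapsto\bigl((\lambda^j\phi|_{U_{i_t}})^{-1}(u_{t-1}+u_{t+1})\bigr)_t
\]
sends $\prod_tU_{i_t}$ continuously into itself. By the Schauder--Tychonoff theorem it has a fixed point, which solves $\lambda^j\phi(u_t)=u_{t-1}+u_{t+1}$. The points $z_t=(1+u_t,\lambda^{-j}(1-u_{t-1}))$ then satisfy
\[
f^2z_t=\bigl(\lambda^{-j}(1+u_{t+1}),1-u_t\bigr).
\]
The next $j$ iterates stay in $R_0$, and $f^{j+2}z_t=z_{t+1}$. The points $z_0$ arising from all such solutions form a compact $f^{j+2}$-invariant set, which factors onto the full shift on $N_j-1$ symbols. By the variational principle, the orbit of this set carries an ergodic measure $\nu_j$ with
\[
h_{\nu_j}(f)\geq\frac{\log(N_j-1)}{j+2}-\frac1j.
\]
The right side tends to $(\log\lambda)/k$. Given a neighborhood of $o$, all but boundedly many of the $j+2$ iterates from $z_t$ to $z_{t+1}$ lie in it, so $\nu_j\to\delta_o$. Proposition~\ref{prop 4.2} gives the lower bound, and Theorem~\ref{thm 1.1} gives the upper bound.
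\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm 1.2}]
Consider two systems $(M_i,f_i)$ with ergodic measures $\mu_i$, one of which is a Dirac mass. Then $\mu_1\times\mu_2$ is ergodic, and it is the only probability measure with these marginals. By compactness, every neighborhood of it contains all measures whose marginals are close enough to $\mu_1$ and $\mu_2$. Products of separated sets are separated, so
\begin{equation}\label{equ 4.1}
\underline h_{\mu_1\times\mu_2}^{PS,r}(f_1\times f_2,M_1\times M_2)\geq\underline h_{\mu_1}^{PS,r}(f_1,M_1)+\underline h_{\mu_2}^{PS,r}(f_2,M_2).
\end{equation}
The identity of $\mathbb T^i$, with a Dirac mass, has lower PS entropy $ir$.

Take the product of Example~\ref{exam 4.3} with the identity of $\mathbb T^{m-2}$. Then $h_\mu=0$ and $\Phi_1^*=\log\lambda$, and the lower PS entropy is at least $mr+(\log\lambda)/k$ by \eqref{equ 4.1}. Theorem~\ref{thm 1.1} gives the reverse inequality for the upper PS entropy.

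If $m\geq4$, take instead the product of Example~\ref{exam 4.3}, the identity of $\mathbb T^{m-4}$, and a hyperbolic automorphism of $\mathbb T^2$ with its Haar measure, of entropy $h$. Then $h_\mu=h$ and $\Phi_1^*=h+\log\lambda$. By Proposition~\ref{prop 4.2} and \eqref{equ 4.1}, the lower PS entropy is at least $mr+h+(\log\lambda)/k$, which is again the right side of \eqref{equ 1.2}. Passing to a power of the automorphism makes $h$ as large as we wish. We can then choose $\lambda>4$ so that $h/(h+\log\lambda)$ is any given number in $(0,1)$.
\end{proof}

\end{document}
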